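# Generic regularity and stability of bang-bang controls in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study affine optimal control problems in three space dimensions in which the second derivative of the maximized functional has the singularity of the Newtonian kernel. The class contains the composite membrane problem, the maximization of the Dirichlet energy, and resource allocation in the logistic equation. Optimal controls are bang-bang, but their switching sets solve an unstable free boundary problem, for which only partial regularity was known in this dimension. We prove that for almost every datum, however smooth, the switching set has no singular point in the domain, the global maximizer is unique, and quadratic growth holds in $L^1$. Volume constraints are allowed, and no comparison principle is assumed.

## 1. Introduction

A control with values in $\{0,1\}$ is a set, and the boundary of this set is called the *switching set*. The bang-bang property says nothing about its shape. Stability and error estimates need more. They typically assume that the switching function $\sigma$ satisfies $|\{|\sigma|\le\varepsilon\}|\le C\varepsilon$, or that $\nabla\sigma\neq0$ where $\sigma=0$, together with a second-order condition giving quadratic growth in $L^1$; see [7, 9].

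Domínguez Corella and Wachsmuth [10] proved that a Baire generic linear perturbation in $L^\infty$ produces a bang-bang strict global optimum, and that a strict optimum is stable exactly when it is bang-bang. Their perturbations are in general discontinuous, and their stability comes without a rate. This leaves open whether the stronger properties above are generic under *smooth* perturbations of the data. For convex problems they need not be: the contact set of an obstacle problem is a singular region that survives such perturbations. We give a positive answer for the opposite sign, that is, for maximization problems whose second derivative is positive at small scales.

We first review what is known. The model case is the composite membrane problem of [3]. Its switching set is analytic in the plane [5], and partial regularity in higher dimensions was obtained in [4, 19]. The underlying equation is the unstable obstacle problem [18], which has singular solutions in three dimensions [1]. For the logistic equation, the bang-bang property was proved in [15]. Ferreri, Mazari-Fouquer and Prunier [12] recently developed a regularity theory for bilinear problems of this kind. Quadratic growth for energy and eigenvalue problems was proved in [2] for large volumes. We know of no result that excludes singular points in three dimensions for a dense set of data.

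Generic regularity is known in low dimensions for the classical obstacle problem [17, 13, 14], for other one-phase problems [11], and for minimal hypersurfaces [6]. These works use an ordered family of solutions, estimate how fast singular points are swept away, and bound the dimension of the set that they fill. We borrow this scheme. The difficulty is that our problems provide no ordered family: a volume constraint, the normalization of an eigenfunction, or the coupling with an adjoint state destroys the comparison principle.

The paper is organized as follows. Section 2 introduces the abstract problem. Section 3 contains the main new tool, which recovers a comparison principle after a change of the parameters.

In Section 4 we turn this into Lipschitz coordinates on the set of maximizers, in which parallel lines are ordered families. This gives Theorem 4.3.

> *For almost every datum, the switching set of every local maximizer is a regular surface.*

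Section 5 is about stability; its main result is Theorem 5.1.

> *For almost every datum, every local maximizer satisfies quadratic growth in $L^1$.*

Section 6 gives examples. In particular, in a smooth three-dimensional domain, the optimal composite membrane has a $C^\infty$ interface for an open and dense set of smooth potentials and volumes. Appendix A contains the blow-up analysis.

The dimension is used twice, in Lemma 3.2 and in the final count of Appendix A. We obtain nothing in dimensions four and higher. Under Neumann conditions we prove regularity only inside the domain.

## 2. The abstract optimal control problem

### 2.1. The model

Let $X\subset\mathbb R^3$ be a bounded connected open set with smooth boundary. Let $Y$ be either $X$ or $\bar X$; these correspond to Dirichlet and Neumann conditions. For $0<m<|X|$, set
$$\mathcal U:=\{u\in L^1(X):0\le u\le1\},\qquad \mathcal U_m:=\Big\{u\in\mathcal U:\int_Xu=m\Big\}.$$
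These sets carry the metric of $L^1$, whose norm is denoted by $|\cdot|_1$. The datum $a$ ranges over an open convex subset $\mathcal A$ of a separable Banach space $E$. Given $\mathcal J:\mathcal A\times\mathcal U\to\mathbb R$, we consider
$$\mathcal P(a):\ \max_{u\in\mathcal U}\mathcal J(a,u),\qquad\qquad \mathcal P(a,m):\ \max_{u\in\mathcal U_m}\mathcal J(a,u).$$
For a kernel $k$ we write $k[v,w]:=\iint k(x,y)v(x)w(y)\,dx\,dy$. In this notation, sets stand for their indicator functions.

**Assumption 2.1.** The following statements hold, with all bounds uniform in $u$ and locally uniform in $a$.

1. $\mathcal J(a_k,u_k)\to\mathcal J(a,u)$ whenever $a_k\to a$ and $u_k\rightharpoonup u$. The functional $\mathcal J(a,\cdot)$ has a Gateaux derivative $Q(a,u)$, and $Q:\mathcal A\times\mathcal U\to C(\bar X)$ is continuous.

2. There are symmetric kernels $K_{a,u}(x,y)$, jointly continuous in $(a,u,x,y)$ for $x\ne y$ in $Y$, such that
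$$Q(a,u+v)-Q(a,u)=\int_0^1\!\!\int_XK_{a,u+\theta v}(\cdot,y)\,v(y)\,dy\,d\theta$$
for $u,u+v\in\mathcal U$. They satisfy $|K_{a,u}|\le C|x-y|^{-1}$. On each compact subset of $Y$ they satisfy $K_{a,u}\ge c|x-y|^{-1}-C$ with $c>0$.

3. $-\Delta Q(a,u)=\alpha u+\beta$ in $X$, where $\alpha\ge0$ and $\beta$ may depend on $(a,u)$ and are bounded in $C^{0,\gamma}_{\rm loc}(X)$ for a fixed $\gamma\in(0,1)$.

4. $\mathcal J(\cdot,u)$ is of class $C^2$ with bounded derivatives. The derivative $\partial_aQ$ exists and is continuous with values in $\mathcal L(E,C(\bar X))$. For every $(a,u)$ and every compact $X_0\subset Y$, the restrictions to $X_0$ of the functions $\partial_aQ(a,u)e$, $e\in E$, are dense in $C(X_0)$.

Item 4 holds for the linear perturbations $\mathcal J(u)-\int\xi u$ of [10], with $a=\xi\in C^k(\bar X)$. It also allows perturbations of the state equation. By items 1 and 3, $Q$ is continuous with values in $C^1_{\rm loc}(X)$.

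Global maximizers exist by weak compactness. If $u$ is a local maximizer in the sense of $L^1$, there is $\lambda\in\mathbb R$, equal to $0$ for $\mathcal P(a)$, such that the *switching function* $\sigma:=Q(a,u)-\lambda$ satisfies
$$u=1\ \text{ a.e. in }\{\sigma>0\},\qquad u=0\ \text{ a.e. in }\{\sigma<0\}.\tag{2.1}$$
For $\mathcal P(a,m)$ the multiplier $\lambda$ is unique, because $X$ is connected and $Q(a,u)$ is continuous.

**Definition 2.2.** The *switching set* is $\Gamma:=\{x\in\bar X:\sigma(x)=0\}$. A point of $\Gamma\cap X$ is *singular* if $\nabla\sigma$ vanishes there. A local maximizer $u$ is *proper* if $\Gamma\subset Y$, and *regular* if it has no singular point. It satisfies *quadratic growth* if, for some $c>0$,
$$\mathcal J(a,u')\le\mathcal J(a,u)-c\,|u'-u|_1^2\quad\text{for all feasible }u'\text{ near }u.$$

In all the examples of Section 6, every local maximizer is proper.

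### 2.2. Stable triples

We treat both problems at once by regarding the multiplier as a parameter. Let $\mathcal L(a,\lambda,u):=\mathcal J(a,u)-\lambda\int u$. To each triple $z=(a,\lambda,u)$ we attach $\sigma$ and $\Gamma$ as above, and we call $z$ proper if $\Gamma\subset Y$.

**Definition 2.3.** Let $\kappa\in\mathbb N$. A triple is *$\kappa$-stable* if it satisfies (2.1) and
$$\mathcal L(a,\lambda,u+v)\le\mathcal L(a,\lambda,u)+\kappa|v|_1^2\tag{2.2}$$
whenever $u+v\in\mathcal U$ and $v$ vanishes outside a set of diameter at most $1/\kappa$.

The $\kappa$-stable triples form a closed set. Indeed, if $u_k\to u$, one tests (2.2) with the control equal to $u+v$ on $\{v\neq 0\}$ and to $u_k$ elsewhere.

**Proposition 2.4.** *Every local maximizer of $\mathcal P(a)$ or $\mathcal P(a,m)$ gives a $\kappa$-stable triple for some $\kappa$.*

*Proof.* This is clear for $\mathcal P(a)$. For $\mathcal P(a,m)$ we must restore the volume at quadratic cost.

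Consider the points of $X$ all of whose neighborhoods meet both $\{u>0\}$ and $\{u<1\}$ in positive measure. There are at least two of them, since $X$ minus a point is connected and $0<m<|X|$. Choose balls $B_1,B_2\Subset X$ with disjoint closures, centered at two such points.

We claim that for every small $\mu\in\mathbb R$ there is a function $w$ of one sign, supported in $B_i$, with
$$u+w\in\mathcal U,\qquad \int w=\mu,\qquad\int|\sigma w|\le C\mu^2.$$
By symmetry, let $\mu<0$. If $u>0$ on a subset of $\Gamma\cap B_i$ of positive measure, take a multiple of $u\chi_{\Gamma\cap B_i}$.

Otherwise $\sigma\ge\varepsilon_0>0$ on some ball inside $B_i$, while $\{\sigma\le0\}\cap B_i$ has positive measure. A family of parallel lines of positive measure meets both of these sets. Since $\sigma$ is Lipschitz on $B_i$, Fubini's theorem gives $|\{0<\sigma<\varepsilon\}\cap B_i|\ge c\varepsilon$ for $\varepsilon<\varepsilon_0$. Take a multiple of the indicator of this set, with $\varepsilon=|\mu|/c$. The claim follows.

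Now let $v$ be as in Definition 2.3, with $\kappa$ large. One of the two balls lies at a fixed positive distance from the support of $v$. Choose $w$ in that ball with $\mu=-\int v$. By Assumption 2.1(2),
$$\mathcal L(a,\lambda,u+v+w)-\mathcal L(a,\lambda,u+v)\ge\int\sigma w-C|v|_1^2\ge-C'|v|_1^2 .$$
The control $u+v+w$ is feasible and close to $u$, so (2.2) holds for large $\kappa$. ∎

## 3. Comparison of stable triples

Throughout this section we fix a proper $\kappa$-stable triple $\bar z=(\bar a,\bar\lambda,\bar u)$. We also fix a compact set $X_0\subset Y$ that is a neighborhood of $\bar\Gamma$ in $\bar X$.

Let $\mathcal N_\rho$ be the set of triples whose three components lie within $\rho$ of those of $\bar z$. For small $\rho$, every triple in $\mathcal N_\rho$ satisfies
$$\sigma\bar\sigma>0\quad\text{and}\quad|\sigma|\ge c>0\qquad\text{on }\bar X\setminus X_0.\tag{3.1}$$

### 3.1. The structural condition

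The usual measure condition on the switching function holds without any genericity, and in a scale invariant form.

**Proposition 3.1.** *There are $M,r_0,\rho>0$ such that every $\kappa$-stable triple in $\mathcal N_\rho$ satisfies*
$$|\{|\sigma|\le\varepsilon\}\cap X_0\cap B_r(x)|\le M\varepsilon r\qquad\text{for all }x,\ \varepsilon>0,\ r\le r_0.\tag{3.2}$$
*In particular $|\Gamma|=0$, and $u=\chi_{\{\sigma>0\}}$ is bang-bang.*

*Proof.* Let $B$ be the set in (3.2). On a subset $B'$ of at least half its measure, we have either $u\le\frac12$ throughout or $u\ge\frac12$ throughout. Accordingly, take $v=\pm\frac12\chi_{B'}$ in (2.2). Taylor's formula gives
$$-\varepsilon|v|_1+\frac12\Big(\frac c{2r}-C\Big)|v|_1^2\le\kappa|v|_1^2 .$$
For small $r$, this gives $|B|\le4|v|_1\le M\varepsilon r$. ∎

### 3.2. The truncated kernel

We split the kernel into a continuous part and a nonnegative part of short range. Partition $\mathbb R^3$ into cubes of side $\ell$, using a grid that is shifted uniformly at random. The probability that $x$ and $y$ lie in the same cube is
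$$\omega(x,y)=\prod_{i=1}^3\big(1-|x_i-y_i|/\ell\big)_+ .$$
Let $K^+(x,y)$ and $K^-(x,y)$ be the supremum and infimum of $K_{a,u}(x,y)$ over $\mathcal N_{2\rho}$.

**Lemma 3.2.** *There are $\ell\le1/(\sqrt3\kappa)$, $c_0>0$ and a symmetric $H\in C(X_0\times X_0)$ with the following properties. First, $\omega[v,v]\ge c_0|v|_1^2$ for every nonnegative $v\in L^1(X)$. Second, for every $\varepsilon>0$ and all small $\rho$,*
$$K^-\ge H-\varepsilon,\qquad K^+(1-\omega)+2\kappa\omega\le H+\varepsilon-2\omega\tag{3.3}$$
*on $X_0\times X_0$, off the diagonal.*

*Proof.* Choose $\ell$ so small that, for $(a,u)$ near $(\bar a,\bar u)$, we have $K_{a,u}\ge2\kappa+2$ on $X_0\times X_0$ wherever $\omega>0$.

The number $\omega[v,v]$ is the mean over grids of $\sum_P(\int_Pv)^2$, where $P$ runs over the cubes. A bounded number of cubes meet $X$, so the Cauchy–Schwarz inequality gives $c_0$.

Since $1-\omega\le\sqrt3|x-y|/\ell$ and $K^+\le C|x-y|^{-1}$, the function $K^+(1-\omega)+(2\kappa+2)\omega$ is bounded above by a constant $L$ independent of $\rho$. By the choice of $\ell$, it is also at most $K^+$.

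The function $\min\{K_{a,u},L\}$ equals $L$ near the diagonal. It is therefore jointly continuous in $(a,u)$ and $(x,y)\in X_0\times X_0$. Hence (3.3) holds with $H:=\min\{K_{\bar a,\bar u},L\}$. ∎

### 3.3. Two inequalities

Let $z=(a,\lambda,u)$ and $z'=(a',\lambda',u')$ be $\kappa$-stable triples in $\mathcal N_\rho$. By (3.1) and Proposition 3.1,
$$u'-u=\chi_{A^+}-\chi_{A^-}$$
for disjoint sets $A^\pm\subset X_0$. On $X_0$, define
$$d:=\partial_aQ(\bar a,\bar u)(a'-a)-(\lambda'-\lambda),\qquad \eta:=d+\int_{X_0}H(\cdot,y)(u'-u)(y)\,dy .$$
Put $D:=|u'-u|_1+\|a'-a\|$. The sign of $d$ does not order the two controls, but the sign of $\eta$ does.

**Proposition 3.3.** *For every $\varepsilon>0$ and all small $\rho$,*
$$2c_0|A^-|\le\big(\varepsilon D-\min\eta\big)_+,\qquad 2c_0|A^+|\le\big(\varepsilon D+\max\eta\big)_+ .\tag{3.4}$$
*Moreover, if $|A^-|=0$, then $\sigma'-\sigma\ge\eta-\varepsilon D$ on $X_0$.*

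*Proof.* We use the exchange argument familiar from submodular minimization, one cube at a time. Let $B$ be the intersection of $A^-$ with a cube. Apply (2.2) to $z$ with $v=-\chi_B$, and to $z'$ with $v=\chi_B$. The sum of the two inequalities is
$$\int_0^1\!\!\int_B\Big[Q(a',u'+\theta\chi_B)-Q\big(a,u-(1-\theta)\chi_B\big)-(\lambda'-\lambda)\Big]\le2\kappa|B|^2 .$$
The two controls in the bracket differ by $\chi_{A^+}-\chi_{A^-\setminus B}$, so the interaction of $B$ with itself has cancelled. Both controls lie between $\min\{u,u'\}$ and $\max\{u,u'\}$, hence within $2\rho$ of $\bar u$. Items 2 and 4 of Assumption 2.1 give
$$\int_B\big(d-\varepsilon\|a'-a\|\big)+K^-[B,A^+]\le K^+[B,A^-\setminus B]+2\kappa|B|^2 .$$
Sum over the cubes and average over the grids. The right-hand side becomes $\big(K^+(1-\omega)+2\kappa\omega\big)[A^-,A^-]$. By Lemma 3.2,
$$\int_{A^-}\eta+2c_0|A^-|^2\le\varepsilon D\,|A^-| .$$
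This proves the first inequality in (3.4). The second follows by exchanging $z$ and $z'$.

If $|A^-|=0$, then on $X_0$
$$\sigma'-\sigma\ge d-\varepsilon\|a'-a\|+\int_{A^+}K^-(\cdot,y)\,dy\ge\eta-\varepsilon D .\qquad∎$$

The same splitting gives an inequality of Gårding type.

**Proposition 3.4.** *There is $c>0$ with the following property. Let $\bar u+v\in\mathcal U$ with $|v|_1$ small, and put $v_0:=v\chi_{X_0}$. Then*
$$\mathcal L(\bar a,\bar\lambda,\bar u)-\mathcal L(\bar a,\bar\lambda,\bar u+v)\ge c\,|v-v_0|_1+\frac{c_0}4|v_0|_1^2-\frac12H[v_0,v_0].$$

*Proof.* We omit $\bar a$ and $\bar\lambda$. By (2.1) and (3.1),
$$\mathcal L(\bar u+v)-\mathcal L(\bar u+v_0)\le-c|v-v_0|_1 .$$
Write $v_0=\sum_jw_j$, where the $w_j$ are the restrictions of $v_0^+$ and $-v_0^-$ to the cubes. Adding these pieces one at a time gives
$$\mathcal L(\bar u+v_0)-\mathcal L(\bar u)=\sum_j\big[\mathcal L(\bar u+w_j)-\mathcal L(\bar u)\big]+\sum_{i<j}K^j[w_i,w_j].$$
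Each $K^j$ is an average of kernels $K_{\bar a,u}$, so $K^-\le K^j\le K^+$. Apply (2.2) to the first sum and average over the grids. The right-hand side is then at most
$$\frac12\sum_\pm\big(K^+(1-\omega)+2\kappa\omega\big)[v_0^\pm,v_0^\pm]-K^-[v_0^+,v_0^-].$$
By Lemma 3.2, this is at most $\frac12H[v_0,v_0]+\frac12(\varepsilon-c_0)|v_0|_1^2$. Take $\varepsilon=c_0/2$. ∎

## 4. Genericity of regular switching sets

### 4.1. Ordered families

The next result is a Sard theorem for ordered solutions of the unstable equation. Its proof is given in Appendix A.

**Proposition 4.1.** *Let $\mathcal B\subset\mathbb R^3$ be an open ball and let $S\subset\mathbb R$. Suppose that functions $\sigma_s\in C^1(\mathcal B)$, $s\in S$, satisfy the following conditions, with constants independent of $s$.*

1. *$-\Delta\sigma_s=\alpha_s\chi_{\{\sigma_s>0\}}+\beta_s$, where $\alpha_s\ge0$ and $\sigma_s,\alpha_s,\beta_s$ are bounded in $C^{0,\gamma}(\mathcal B)$.*
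2. *$|\{|\sigma_s|\le\varepsilon\}\cap B_r(x)|\le M\varepsilon r$ whenever $B_r(x)\subset\mathcal B$ and $r\le r_0$.*
3. *$\sigma_{s'}-\sigma_s\ge(s'-s)/2$ in $\mathcal B$ whenever $s'>s$.*

*Then the set of $s$ for which $\sigma_s$ and $\nabla\sigma_s$ have a common zero in $\mathcal B$ is Lebesgue null.*

### 4.2. Lipschitz coordinates

We now specify the meaning of "almost every". Fix $a_0\in\mathcal A$ and a sequence $(e_i)$ with dense span in $E$. Require that $\sum\|e_i\|$ be finite and smaller than the distance from $a_0$ to $E\setminus\mathcal A$. Set
$$a(t):=a_0+\sum_it_ie_i,\qquad t\in T:=[-1,1]^{\mathbb N}.$$
The set $T$ carries the uniform product measure. "Almost every datum" means almost every $t$ for $\mathcal P(a(t))$, and almost every $(t,m)$ for $\mathcal P(a(t),m)$. The vectors $e_i$ may be as small and as smooth as we wish.

Let $\bar z$ and $X_0$ be as in Section 3, and put $\varphi_i:=\partial_aQ(\bar a,\bar u)e_i$. These functions span a dense subspace of $C(X_0)$. Hence there are $N\in\mathbb N$, $\pi\in\mathbb R^N$ and $\psi_1,\dots,\psi_N\in C(X_0)$ such that, on $X_0$,
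$$\Big|H(x,y)-\sum_{i\le N}\varphi_i(x)\psi_i(y)\Big|\le\frac{c_0}{20},\qquad 1\le\sum_{i\le N}\pi_i\varphi_i\le2.\tag{4.1}$$
Define
$$q_i(t,u):=t_i+\int_{X_0}\psi_iu,\qquad i=1,\dots,N .$$

**Lemma 4.2.** *The following holds for small $\rho$. Fix $(t_i)_{i>N}$, and let $Z$ be the set of $(t_1,\dots,t_N,\lambda,u)$ such that $(a(t),\lambda,u)$ is $\kappa$-stable and lies in $\mathcal N_\rho$.*

1. *The map $(q,\lambda):Z\to\mathbb R^{N+1}$ is injective and has a Lipschitz inverse on its image.*
2. *If two elements of $Z$ satisfy $\lambda'=\lambda$ and $q'-q=s\pi$ with $s>0$, then $\sigma'-\sigma\ge s/2$ on $X_0$.*

*Proof.* Take two elements of $Z$. Put $U:=|u'-u|_1$ and
$$g:=\sum_{i\le N}(q_i'-q_i)\varphi_i-(\lambda'-\lambda).$$
By (4.1), $|\eta-g|\le c_0U/20$. By the definition of $q$, the quantities $|t'-t|$ and $D$ are at most $C(|q'-q|+U)$, where $C$ does not depend on $\rho$. We may therefore choose $\varepsilon$ in Proposition 3.3 so small that
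$$\varepsilon D\le\frac{c_0}{20}U+\frac{|q'-q|}{10|\pi|}.$$
Adding the two inequalities in (3.4) gives
$$\frac9{10}c_0U\le\max|g|+\frac{|q'-q|}{10|\pi|}.$$
This proves the first statement.

In the situation of the second statement, $s\le g\le2s$, and so $c_0U\le3s$. It follows that
$$\eta-\varepsilon D\ge s-\frac{c_0}{10}U-\frac s{10}\ge\frac s2 .$$
By Proposition 3.3, $|A^-|=0$ and $\sigma'-\sigma\ge s/2$. ∎

**Theorem 4.3.** *For almost every datum, every proper local maximizer of $\mathcal P(a(t))$, respectively of $\mathcal P(a(t),m)$, is bang-bang and regular.*

*Proof.* Fix $\kappa$. Let $\mathcal S$ be the set of $(t,\lambda,u)$ for which $(a(t),\lambda,u)$ is $\kappa$-stable, is proper and has a singular point. For the unconstrained problem we also require $\lambda=0$.

This is a Borel subset of the Polish space $T\times\mathbb R\times\mathcal U$, because $Q$ is continuous with values in $C(\bar X)\cap C^1_{\rm loc}(X)$. The continuous images of its Borel subsets are analytic, hence measurable. This justifies the uses of Fubini's theorem below.

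By Propositions 2.4 and 3.1, it suffices to show that $\mathcal S$ has a null image under $(t,\lambda,u)\mapsto t$, respectively under $(t,\lambda,u)\mapsto(t,\int u)$. By the Lindelöf property, we may work in one of the neighborhoods of Lemma 4.2. By Fubini's theorem, we may fix $(t_i)_{i>N}$. Let $Z_{\rm s}\subset Z$ be the corresponding part of $\mathcal S$.

Fix $\lambda$ and a line $\{q_0+s\pi:s\in\mathbb R\}$. By Lemma 4.2, each point of the line corresponds to at most one element of $Z$, and the resulting switching functions $\sigma_s$ satisfy condition 3 of Proposition 4.1 on $X_0$. Conditions 1 and 2 hold on every ball compactly contained in the interior of $X_0$, by Assumption 2.1(3) and Proposition 3.1. By (3.1), countably many such balls contain all singular points. Hence the line meets the image of $Z_{\rm s}$ in a null set.

For the unconstrained problem, it follows that $q(Z_{\rm s})$ is null in $\mathbb R^N$. By Lemma 4.2, $(t_1,\dots,t_N)$ is a Lipschitz function of $q$, so its values on $Z_{\rm s}$ form a null set.

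For the constrained problem, $(q,\lambda)(Z_{\rm s})$ is null in $\mathbb R^{N+1}$. The vector $(t_1,\dots,t_N,\int u)$ is a Lipschitz function of $(q,\lambda)$, and we conclude in the same way. ∎

If the switching sets stay away from the boundary, regularity is also generic in the topological sense.

**Corollary 4.4.** *Suppose that $\Gamma\subset X$ for every global maximizer and every datum. Then the data for which all global maximizers are regular form an open and dense subset of $\mathcal A$, respectively of $\mathcal A\times(0,|X|)$.*

*Proof.* Density follows from Theorem 4.3, since $a_0$ is arbitrary and $\sum\|e_i\|$ may be taken small.

For openness, let a sequence of data converge to a datum whose global maximizers are all regular. Along a subsequence, any corresponding global maximizers converge weakly to a global maximizer $u$. Since $u$ is bang-bang, the convergence is strong; see [10].

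The multipliers are bounded, and they converge by uniqueness. So the switching functions converge in $C(\bar X)$ and in $C^1_{\rm loc}(X)$. Since the limit has a compact zero set in $X$ on which its gradient does not vanish, the same is true far along the subsequence. ∎

## 5. Stability under perturbations

We combine Proposition 3.4 with the almost everywhere second differentiability of convex functions of one variable. The use of value functions to obtain generic growth is classical in finite dimensions.

**Theorem 5.1.** *For almost every datum, every proper local maximizer satisfies quadratic growth. If $u\mapsto\partial_a\mathcal J(a,u)$ is injective on the feasible set for every datum, then for almost every datum the global maximizer is unique.*

*Proof.* Let $\mathcal O$ be a closed ball of $\mathcal U$ with rational radius and with center in a fixed countable dense set. Let $V(t)$ be the maximum of $\mathcal J(a(t),\cdot)$ over the feasible controls in $\mathcal O$, when there are any. This function is upper semicontinuous, also jointly with $m$ in the constrained case. By Assumption 2.1(4), it is semiconvex in each $t_i$.

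Hence, for almost every datum, $V$ has a second-order expansion in each variable $t_i$, simultaneously for all $\mathcal O$ and $i$. Fix such a datum, and put
$$a:=a(t),\qquad \ell_i(u):=\partial_a\mathcal J(a,u)e_i .$$
If $\bar u$ attains $V(t)$, then $\partial_{t_i}V(t)=\ell_i(\bar u)$. Taking $\mathcal O=\mathcal U$ proves the uniqueness statement.

Now let $\bar u$ be a proper local maximizer. Choose $\mathcal O$ so that $\bar u$ lies in its interior and attains $V(t)$. For feasible $u\in\mathcal O$ and small $|s|$, varying $t_i$ by $s$ gives
$$\mathcal J(a,u)+s\ell_i(u)\le\mathcal J(a,\bar u)+s\ell_i(\bar u)+C_is^2 .$$
The function $\ell_i$ is bounded, so we may take $s$ to be a small multiple of $\ell_i(u)-\ell_i(\bar u)$. This gives
$$\mathcal J(a,\bar u)-\mathcal J(a,u)\ge c_i\big(\ell_i(u)-\ell_i(\bar u)\big)^2,\qquad c_i>0.\tag{5.1}$$

Suppose that quadratic growth fails. Then there are feasible controls $\bar u+v_k$, with $0<|v_k|_1\to0$, such that
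$$\mathcal J(a,\bar u)-\mathcal J(a,\bar u+v_k)=o(|v_k|_1^2).$$
This difference equals the corresponding difference of $\mathcal L$. Put $v_{k,0}:=v_k\chi_{X_0}$. Since $H$ is bounded, Proposition 3.4 gives $|v_k-v_{k,0}|_1=O(|v_k|_1^2)$.

By the continuity of $\partial_aQ$,
$$\ell_i(\bar u+v_k)-\ell_i(\bar u)=\int\varphi_iv_k+o(|v_k|_1).$$
So (5.1) gives $\int\varphi_iv_{k,0}=o(|v_k|_1)$ for every $i$. The kernel $H$ is a uniform limit of finite sums $\sum\varphi_i(x)\psi_i(y)$, and therefore $H[v_{k,0},v_{k,0}]=o(|v_k|_1^2)$. Proposition 3.4 now gives $|v_{k,0}|_1^2=o(|v_k|_1^2)$. This is a contradiction. ∎

For almost every datum, the qualitative stability of [10] thus becomes a Lipschitz estimate.

**Corollary 5.2.** *For almost every datum and every proper local maximizer $\bar u$, there are $C,r>0$ with the following property. If $\xi\in L^\infty(X)$ and $u_\xi$ maximizes $\mathcal J(a,u)-\int\xi u$ over the feasible controls with $|u-\bar u|_1\le r$, then*
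$$|u_\xi-\bar u|_1\le C|\xi|_{L^\infty(X)} .$$

*Proof.* By Theorem 5.1,
$$c|u_\xi-\bar u|_1^2\le\mathcal J(a,\bar u)-\mathcal J(a,u_\xi)\le|\xi|_{L^\infty(X)}|u_\xi-\bar u|_1 .\qquad∎$$

## 6. Examples of the theory

Let $G_0$ be the Green function of $-\Delta$ with Dirichlet conditions, or of $1-\Delta$ with Neumann conditions. It satisfies the bounds in Assumption 2.1(2), with $Y=X$ and $Y=\bar X$ respectively. In three dimensions, $x\mapsto G_0(x,\cdot)$ is continuous from $\bar X$ to $L^2(X)$.

If a bounded potential is added to the operator, the resolvent identity shows that the new Green function differs from $G_0$ by a continuous function on $\bar X\times\bar X$. On bounded sets of potentials, this difference depends continuously on the potential in $L^1$. The same holds for the reduced resolvent at the principal eigenvalue.

In all three examples, items 1 and 4 of Assumption 2.1, apart from the density condition, follow from elliptic estimates and the implicit function theorem. We check the remaining conditions. The integer $k\ge3$ is arbitrary.

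### 6.1. The composite membrane

Fix $\tau>0$. Let $\Lambda(V,u)$ be the first Dirichlet eigenvalue of $-\Delta+V-\tau u$, and let $w>0$ be its $L^2$-normalized eigenfunction. The problem is to minimize $\Lambda(V,\cdot)$ over $\mathcal U_m$. For $V=0$, this is the problem of [3].

Take $\mathcal J=-\Lambda$, $a=V\in C^k(\bar X)$ and $Y=X$. If $R$ denotes the reduced resolvent, then
$$Q=\tau w^2,\qquad K(x,y)=2\tau^2w(x)R(x,y)w(y),\qquad\partial_VQ\,e=-2\tau w\,R(we).$$
Moreover,
$$-\Delta Q=2\tau^2w^2u+2\tau\big((\Lambda-V)w^2-|\nabla w|^2\big).$$
This gives items 2 and 3.

For density, let $\varphi\in C_c^\infty(X)$. After a change outside $X_0$, we may assume that $\varphi$ is orthogonal to $w$. Then $\varphi=R(we)$ for the bounded function $e=(-\Delta+V-\tau u-\Lambda)\varphi/w$. Approximating $e$ in $L^2$ by smooth functions approximates $\varphi$ uniformly. Since $w>0$ on $X_0$, density follows.

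Every local maximizer is proper. Indeed, $\lambda\le0$ would force $u=1$, so $\sigma=-\lambda<0$ on $\partial X$. Finally, $\partial_V\mathcal J=-w^2$ determines $\Lambda+\tau u$, and hence determines $u\in\mathcal U_m$.

**Theorem 6.1.** *For almost every $(V,m)$, the composite membrane problem has exactly one solution. It is the indicator of a set compactly contained in $X$ with $C^1$ boundary, and*
$$\Lambda(V,u)\ge\Lambda(V,\bar u)+c\,|u-\bar u|_1^2\qquad\text{for all }u\in\mathcal U_m ,$$
*where $\bar u$ is the solution and $c>0$. For an open and dense set of $(V,m)\in C^\infty(\bar X)\times(0,|X|)$, every solution has a $C^\infty$ interface.*

*Proof.* Theorems 4.3 and 5.1 give the first part, with the inequality near $\bar u$. It extends to all of $\mathcal U_m$ because every minimizing sequence converges weakly, hence strongly, to $\bar u$.

For the second part, choose $a_0$ and the $e_i$ smooth, with $\sum_i\|e_i\|_{C^j}$ finite for every $j$ and as small as required. Then Theorem 4.3 and Corollary 4.4 give an open and dense set on which all solutions are regular.

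Higher regularity is the usual bootstrap. We use the following classical fact [16]: for $j\ge1$, the Newtonian potential of a $C^{j-1,\gamma}$ density on a $C^{j,\gamma}$ domain is $C^{j+1,\gamma}$ up to the boundary from either side. A regular $\Gamma$ is $C^{1,\gamma}$. If $\Gamma$ is $C^{j,\gamma}$, then $w$, and hence $\sigma$, is $C^{j+1,\gamma}$ from either side. Since $\nabla\sigma\ne0$ on $\Gamma$, the surface is $C^{j+1,\gamma}$. ∎

### 6.2. The Dirichlet energy

Let $-\Delta y=u+f$ with $y=0$ on $\partial X$. We maximize $\mathcal J=\frac12\int|\nabla y|^2$ over $\mathcal U_m$. The datum is $a=f\in C^k(\bar X)$ with $f>0$ on $\bar X$.

Here $Q=y$ and $K=G_0$. The derivative $\partial_fQ$ is the Green operator, whose range contains $C_c^\infty(X)$. Local maximizers are proper as in Section 6.1, and $\partial_f\mathcal J=y$ determines $u$. All the results of Sections 4 and 5 apply.

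### 6.3. Resource allocation in the logistic equation

Let $r>0$ be a constant, and let $y$ be the positive solution of
$$-\Delta y=y(r+u-y)\ \text{ in }X,\qquad\partial_\nu y=0\ \text{ on }\partial X .$$
Then $r\le y\le r+1$. Let $\psi$ be smooth with $\psi'>0$. We maximize
$$\mathcal J(\xi,u)=\int_X\psi(y)-\int_X\xi u$$
over $\mathcal U$ or $\mathcal U_m$. The datum is the price $a=\xi\in C^k(\bar X)$, and $Y=\bar X$.

The operator $-\Delta-(r+u)+y$ has principal eigenvalue zero, so $-\Delta-(r+u)+2y$ is coercive. Let $G$ be its Green function, and put $p:=G\psi'(y)>0$. Then $Q=yp-\xi$, and
$$K(x,x')=G(x,x')\big[p(x)y(x')+y(x)p(x')\big]+y(x)y(x')\int_XG(x,\cdot)\big(\psi''(y)-2p\big)G(\cdot,x').$$
The last term is continuous on $\bar X\times\bar X$, which gives item 2. Item 3 holds with $\alpha=2yp$. Density is clear because $\partial_\xi Q\,e=-e$, and $\partial_\xi\mathcal J=-u$ is injective.

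Thus, for almost every smooth price, and almost every volume in the constrained case, the optimal distribution of resources is unique. It is bang-bang, has no singular point in $X$, and satisfies quadratic growth.

## Appendix A. A Sard theorem for ordered families

We prove Proposition 4.1. It suffices to consider singular points in a fixed compact set $\mathcal B'\subset\mathcal B$. Constants may depend on $\mathcal B'$ and on the constants in the hypotheses.

### A.1. Blow-ups

Let $x_0\in\mathcal B'$ be a singular point of $\sigma=\sigma_s$. For small $r$, put
$$\sigma^r(x):=r^{-2}\sigma(x_0+rx).$$
As in [1], we separate the harmonic quadratic part. Let $P_r$ be the homogeneous quadratic polynomial whose Hessian is the trace-free part of the mean of $D^2\sigma$ over $B_r(x_0)$.

Since $\Delta\sigma$ is bounded, $D^2\sigma$ is locally in BMO. The inequalities of John–Nirenberg and Morrey, together with $\sigma(x_0)=0$ and $\nabla\sigma(x_0)=0$, give
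$$|P_r-P_{r'}|\le C\big(1+|\log(r/r')|\big),\qquad\|\sigma^r-P_r\|_{C^{1,1/2}(B_R)}\le C_R\tag{A.1}$$
whenever $r'$ and $Rr$ are small. In particular, for $x$ near $x_0$,
$$|\sigma(x)|\le C|x-x_0|^2\,\big|\log|x-x_0|\big|.\tag{A.2}$$
Put $n_r:=1+|P_r|$ and $\mathcal Dh:=x\cdot\nabla h-2h$. We measure the failure of homogeneity by
$$\delta(r):=n_r^{-1}\|\mathcal D\sigma^r\|_{L^2(B_1)} .$$

**Lemma A.1.** *At every singular point, $\delta(r)\to0$ as $r\to0$.*

*Proof.* We use the Weiss functional, as in [18, 20]:
$$W(r):=\int_{B_1}\Big(|\nabla\sigma^r|^2-2\alpha(x_0)(\sigma^r)^+-2\beta(x_0)\sigma^r\Big)-2\int_{\partial B_1}(\sigma^r)^2 .$$
We have $r\partial_r\sigma^r=\mathcal D\sigma^r=\mathcal D(\sigma^r-P_r)$, which is bounded on $B_1$ by (A.1). Integration by parts and the Hölder continuity of $\alpha$ and $\beta$ give
$$rW'(r)=2\int_{\partial B_1}(\mathcal D\sigma^r)^2+O(r^\gamma).$$
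So $W(0^+)$ exists in $[-\infty,\infty)$.

If $W(0^+)=-\infty$, then $n_r\to\infty$, because $|W(r)|\le Cn_r^2$. In this case $\delta(r)\le C/n_r\to0$.

Otherwise $\rho^{-1}\|\mathcal D\sigma^\rho\|^2_{L^2(\partial B_1)}$ is integrable near $\rho=0$. Then
$$\delta(r)^2\le\int_0^r\|\mathcal D\sigma^\rho\|^2_{L^2(\partial B_1)}\frac{d\rho}\rho\longrightarrow0 .\qquad∎$$

The next lemma shows that the singular points of the whole family lie near lines. Arguments with ordered cones of this kind appear in [6, 11].

**Lemma A.2.** *For every $\varepsilon>0$ there is $\vartheta>0$ with the following property. Let $S'\subset S$ be such that*
$$|\alpha_s-\alpha_{s'}|+|\beta_s-\beta_{s'}|\le\vartheta\quad\text{in }\mathcal B,\ \text{ for }s,s'\in S',$$
*and let $0<r_1\le\vartheta$. Let $\Sigma$ be the set of points of $\mathcal B'$ that are singular for some $s\in S'$ and at which $\delta\le\vartheta$ on $(0,r_1]$. Then, for $x\in\Sigma$ and $r\le\vartheta r_1$, the set $\Sigma\cap B_r(x)$ lies within distance $\varepsilon r$ of a line through $x$.*

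*Proof.* Suppose that the statement fails along a sequence $\vartheta_k\to0$, at points $x_k$ and radii $r_k$. Let $\sigma_k$ be the function that is singular at $x_k$, and let $n_k$ be the value of $n_{r_k}$ there.

By (A.1), a subsequence of $\sigma_k^{r_k}/n_k$ converges in $C^1_{\rm loc}(\mathbb R^3)$ to a function $h$. For each fixed $R$, we have $\delta(Rr_k)\to0$ and $n_{Rr_k}\le C_Rn_k$. So $h$ is homogeneous of degree two.

The function $h$ is not a function of one variable; in particular $h\neq0$. To see this, pass to a further subsequence.

- If $n_k\to\infty$, then $h$ is a nonzero harmonic quadratic polynomial.
- If $n_k$ is bounded, condition 2 passes to the limit and gives $|\{|h|<\mu\}\cap B_1|\le C\mu$. For a 2-homogeneous function of one variable, this measure is at least $c\sqrt\mu$ when $\mu$ is small.

Hence the subspace $\{\zeta:\partial_\zeta h\equiv0\}$ lies in a line $\mathcal T$ through the origin.

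By assumption, there are points $x_k'$ of the corresponding sets $\Sigma\cap B_{r_k}(x_k)$ at distance more than $\varepsilon r_k$ from $x_k+\mathcal T$. Along a subsequence,
$$(x_k'-x_k)/r_k\to\zeta\notin\mathcal T .$$
Define $\sigma_k'$, $n_k'$ and $h'$ at $x_k'$ in the same way. By condition 3, we may assume that $\pm(\sigma_k'-\sigma_k)\ge0$ with a fixed sign. Since $\alpha_s\ge0$, this nonnegative function has Laplacian at most $\vartheta_k$.

Rescale it around $x_k$ and divide by $r_k^2\max\{n_k,n_k'\}$. In the limit we obtain a nonnegative superharmonic function on $\mathbb R^3$,
$$v=\pm\big(c'h'(\cdot-\zeta)-ch\big),\qquad c,c'\ge0,\quad\max\{c,c'\}=1 .$$
Its means over spheres centered at the origin are at most $v(0)$.

As $R\to\infty$, the functions $R^{-2}v(R\,\cdot)$ converge to $\pm(c'h'-ch)$. This limit is nonnegative and has zero spherical means, so $c'h'=ch$. Since $h$ and $h'$ are nonzero, $c>0$.

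It follows that $R^{-1}v(R\,\cdot)$ converges to $\mp c\,\partial_\zeta h$. This limit vanishes for the same reason. Thus $\zeta\in\mathcal T$, a contradiction. ∎

### A.2. The counting argument

*Proof of Proposition 4.1.* Consider a subset of a ball of radius $r$ that lies within $\varepsilon r$ of a line. It can be covered by $C_0/\varepsilon$ balls of radius $4\varepsilon r$ centered in the subset, where $C_0$ is an absolute constant. Fix $\varepsilon<1/8$ with $C_0/\varepsilon\le(4\varepsilon)^{-3/2}$, and take $\vartheta$ from Lemma A.2.

By the Arzelà–Ascoli theorem, $S$ splits into finitely many sets $S'$ as in that lemma. By Lemma A.1, the singular points in $\mathcal B'$ are then covered by countably many of the sets $\Sigma$. Fix one of them. Iterating Lemma A.2, we cover $\Sigma$ by $Cr^{-3/2}$ balls of radius $r$, along a sequence $r\to0$.

Let $x$ and $x'$ be points of $\Sigma$ in one such ball, singular for $s$ and $s'$ respectively. By condition 3 and (A.2),
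$$\tfrac12|s-s'|\le|\sigma_s(x')-\sigma_{s'}(x')|=|\sigma_s(x')|\le Cr^2|\log r| .$$
The parameters with a singular point in $\Sigma$ therefore have outer measure at most $Cr^{1/2}|\log r|$. This tends to zero with $r$. ∎
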